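# Two-sided moment estimates for additive functionals of Markov processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the $L^p$ norm of an additive functional of an arbitrary Markov chain, up to an absolute constant, for every $p\ge2$ and every sample length. No stationarity, mixing or boundedness is assumed. For a stationary reversible process in continuous time, with invariant law $\mu$ and Dirichlet form $\mathcal E$, the result reads
$$
\Big\|\frac1t\int_0^t f(X_s)\,ds\Big\|_p\asymp\sup\Big\{|\mu(fg^{2-2/p})|:\ g\ge0,\ \mu(g^2)+\frac tp\,\mathcal E(g)\le1\Big\}.
$$
We deduce a Peskun comparison theorem for all moments, and dimension-free Rosenthal and Bernstein inequalities for unbounded functions. We also find the optimal concentration rate for the diffusions studied by Aeckerle-Willems, Strauch and Trottner.

## 1. Introduction

### Previous results

How far does a sum $\sum f(X_k)$ deviate at a given sample size and confidence level? For independent symmetric or nonnegative summands, Latała [11] answered this by computing every moment up to an absolute constant. For Markov processes, variational formulas are classical in two regimes: the variance (Kipnis–Varadhan [10]) and large deviations as $t\to\infty$ (Donsker–Varadhan [6]).

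The general finite-time results are upper bounds.

- Wu [18] bounded tails through the Dirichlet form. Bernstein inequalities hold under spectral or functional inequalities [13, 8]. For bounded $f$, Zhu [19], improving on Huang–Li [9], needs only a singular-value gap.
- For $f\in L^p$ and an absolute spectral gap $\lambda$, Naor, Rao and Regev [14] bounded the $L^p$ error of the average by $C\sqrt{p/(\lambda n)}\,\|f\|_p$.
- Under drift or mixing conditions there are the inequalities of Cattiaux–Guillin [4], Adamczak–Bednorz [1] and Durmus et al. [7].
- Aeckerle-Willems, Strauch and Trottner [2] treated polynomially growing functions of subexponentially ergodic diffusions. Their Remark 3.6 leaves open the improvement of their rate.

We prove matching upper and lower bounds for each individual chain and functional. To my knowledge, no such estimate was known for general $p$, even for finite reversible chains.

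### Main theorems

Throughout, $p\ge2$ and $q=p/(p-1)\in(1,2]$. State spaces are standard Borel. Numerical constants are not optimized.

Let $X_0,\dots,X_n$ be a Markov chain, possibly inhomogeneous, with any initial law. Consider sequences $H=(H_k)_{k=1}^n$ of nonnegative variables $H_k=H_k(X_{k-1},X_k)\in L^q$. Put
$$
J_k(H_k)=EH_k^q-E\big(E[H_k|X_{k-1}]^q\big),\qquad 
\mathcal C(H)=E\big(E[H_1|X_0]^q\big)+\sum_{k=1}^nJ_k(H_k).
$$
Call $H$ *consistent* if $E[H_k|X_k]=E[H_{k+1}|X_k]$ for $1\le k<n$. The cost $\mathcal C$ is an $L^q$ analogue of the Bethe entropy of statistical physics.

**Theorem 1.** Let $S=\sum_{k=1}^nF_k$ with $F_k=F_k(X_{k-1},X_k)\in L^p$, and set
$$
N_p=\sup\Big\{\Big|\sum_kE[F_kH_k]\Big|:\ H\text{ consistent},\ \mathcal C(H)\le1\Big\}.
$$
Then $N_p/600\le\|S\|_p\le2^{1/p}N_p$.

The quantity $N_p$ comes from a convex optimization problem that involves only the laws of consecutive pairs. The Markov and Paley–Zygmund inequalities turn the theorem into tail bounds with absolute constants:
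$$
P(|S|>CN_p)\le e^{-p},\qquad P(|S|\ge cN_p)\ge(cN_p/N_{2p})^{2p}.
$$
The second bound assumes $F_k\in L^{2p}$ and $S\ne0$.

For a stationary chain with marginal $\mu$, one step suffices. For $0\le H=H(X_0,X_1)\in L^q$, define
$$
h(X_0)=E[H|X_0],\qquad \bar h(X_1)=E[H|X_1],\qquad J(H)=EH^q-\mu(h^q).
$$

**Theorem 2.** Let $X$ be stationary, $F(X_0,X_1)\in L^p$, and $S_m=\sum_{k=1}^mF(X_{k-1},X_k)$. Set
$$
V_{n,p}=n\sup\big\{|E[FH]|:\ H\ge0,\ \mu(h^q)+nJ(H)+n^q\|\bar h-h\|_q^q\le1\big\}.
$$
Then $V_{n,p}/1202\le\max_{m\le n}\|S_m\|_p\le4V_{n,p}$.

Now let $X$ be a stationary Markov process in discrete or continuous time. In discrete time, $ds$ denotes counting measure. In continuous time, assume that $X$ is jointly measurable and its semigroup is strongly continuous on $L^2(\mu)$. Put
$$
A_tf=\frac1t\int_{[0,t)}f(X_s)\,ds,\qquad 
\mathcal E(g)=\sup_{\delta>0}\frac1{2\delta}E\big(g(X_\delta)-g(X_0)\big)^2,
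$$
where $\delta$ runs over the time set. Let $\mathcal E_0\le\mathcal E$ denote the term $\delta=1$ in discrete time, and the $\liminf$ as $\delta\downarrow0$ in continuous time. For reversible processes, both equal the usual Dirichlet form by the spectral theorem. A chain is *lazy* if its kernel is $(I+\hat P)/2$ for a Markov kernel $\hat P$.

**Theorem 3.** For $f\in L^p(\mu)$ set
$$
\mathcal W_{t,p}(f)=\sup\Big\{|\mu(fg^{2/q})|:\ g\ge0,\ \mu(g^2)+\frac tp\,\mathcal E(g)\le1\Big\}.
$$
Then $\|A_tf\|_p\le5\,\mathcal W_{t,p}(f)$. If $X$ is reversible, and lazy when time is discrete, then also
$$
\|A_tf\|_p\ge\mathcal W_{t,p}(f)/4800 .
$$

### Consequences

**Corollary 4 (comparison of all moments).** Let $X$ be reversible, and lazy when time is discrete. Let $X'$ be any stationary Markov process as above, with the same marginal. If $t'\mathcal E'\ge t\mathcal E$, then
$$
\|A'_{t'}f\|_p\le24000\,\|A_tf\|_p\qquad\text{for all }p\ge2,\ f\in L^p(\mu).
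$$

Indeed, the hypothesis gives $\mathcal W'_{t',p}\le\mathcal W_{t,p}$. Such comparisons are known for asymptotic variances [16] and large deviation rates [17].

For centered $f$, let $\|f\|_{-1}$ be the least constant such that $|\mu(f\varphi)|\le\|f\|_{-1}\mathcal E(\varphi)^{1/2}$ for all $\varphi$. For reversible processes in continuous time, $2\|f\|_{-1}^2$ is the asymptotic variance [10].

**Corollary 5 (Rosenthal inequality).** Suppose $\lambda\operatorname{Var}_\mu\varphi\le\mathcal E(\varphi)$ for all $\varphi\in L^2(\mu)$. Then, for centered $f\in L^p(\mu)$,
$$
\|A_tf\|_p\le40\|f\|_{-1}\sqrt{\frac pt}+10\Big(\frac p{\lambda t}\Big)^{1-1/p}\|f\|_p,\qquad \|f\|_{-1}\le\frac{\|f\|_2}{\sqrt\lambda}.
$$
The hypothesis holds under the singular-value gap $\|L\varphi\|_2\ge4\lambda\|\varphi\|_2$ for centered $\varphi$. Here $L$ is the generator, or $P-I$ in discrete time.

Up to constants, this sharpens the scalar bound of [14] under a weaker assumption. Since $\|f\|_p\le\|f\|_\infty^{1-2/p}\|f\|_2^{2/p}$, it also contains the Bernstein inequality of [19] under a singular-value gap, and extends it to all $f\in L^p$.

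**Corollary 6 (no gap).** Let $\beta,\theta\ge0$ and $\tau>0$. Suppose that for all $r\ge1$ and bounded $\varphi$,
$$
\operatorname{Var}_\mu\varphi\le\tau r^\beta\mathcal E_0(\varphi)+e^{-r}\|\varphi\|_\infty^2 .
$$
If $f$ is centered and $\|f\|_r\le r^\theta$ for all $r\ge1$, then
$$
\|A_tf\|_p\le40\|f\|_{-1}\sqrt{\frac pt}+C_{\beta,\theta}\,\frac{\tau p}t\Big(p+\log_+\frac t\tau\Big)^{\beta+\theta}.
$$

Finally, consider the setting of [2]. Let $X$ be the stationary solution of $dX=b(X)dt+\sigma(X)dW$ in $\mathbb R^d$. The drift $b$ is locally Lipschitz with $|b(x)|\le C(1+|x|^{\kappa'})$. The matrix $\sigma$ is bounded, uniformly continuous and locally Lipschitz, and $\sigma\sigma^\top$ is uniformly elliptic. For some $\kappa\in[-1,1)$ and $\mathfrak r>0$,
$$
\langle b(x),x/|x|\rangle\le-\mathfrak r|x|^{-\kappa}\qquad\text{for large }|x|.
$$
Reversibility is not assumed.

**Theorem 7.** Let $\eta\ge0$, $|f(x)|\le1+|x|^\eta$ and $\mu(f)=0$. Put $\gamma=\max\{1,\frac{\eta+1+\kappa}{1-\kappa}\}$.

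(a) There is $C=C(b,\sigma,\eta)$ such that for all $t>0$ and $u\ge1$,
$$
P\Big(\Big|\int_0^tf(X_s)ds\Big|>C(\sqrt{tu}+u^\gamma)\Big)\le2e^{-u}.
$$

(b) Take $\sigma=\sqrt2I$ and $b=-\nabla U$, where $U=(1+|x|^2)^{(1-\kappa)/2}$. Suppose $\eta+2\kappa\ge0$ and $f(x)\ge c|x|^\eta$ outside a ball, with $c>0$. Then, uniformly in $t>0$ and $p\ge2$,
$$
\Big\|\int_0^tf(X_s)ds\Big\|_p\asymp\min\big\{tp^{\eta/(1-\kappa)},\ \sqrt{tp}+p^\gamma\big\}.
$$

The threshold in [2, Theorem 3.2] is $C\sqrt{tu}\;u^{(\eta+\kappa'+\kappa+1)/(1-\kappa_+)}$. Part (a) replaces the extra factor by an additive term, and part (b) shows that its exponent is optimal. For particular one-dimensional diffusions with $\kappa<0$, this exponent appears in the large deviation asymptotics of [3].

## 2. Proof of Theorem 1

Write $\mathcal F_k=\sigma(X_0,\dots,X_k)$. For $a,b\ge0$ let
$$
B(a,b)=a^q-b^q-qb^{q-1}(a-b).
$$
The convexity in the next lemma is familiar from the theory of $\Phi$-entropies [12, 5].

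**Lemma 8.** The function $B$ is jointly convex, and $B(a+c,b+c)\le B(a,b)$ for $c\ge0$. Moreover,
$$
(q-1)(a^{q/2}-b^{q/2})^2\le B(a,b)\le(q-1)b^{q-2}(a-b)^2,\tag{1}
$$
where the second inequality assumes $b>0$.

*Proof.* Taylor's formula gives
$$
B(a,b)=q(q-1)\int_0^1(1-s)\frac{(a-b)^2}{(sa+(1-s)b)^{2-q}}\,ds .
$$
The function $v^2/w$ is convex and decreases in $w$. The denominator above is concave and nondecreasing in $(a,b)$. This proves the first two claims.

For (1), take $b=1$ by homogeneity and put $v=a^{q/2}$. The two inequalities become
$$
qv^{2/q}\le(2-q)v^2+2(q-1)v,\qquad a^q\le(q-1)a^2+(2-q)a.
$$
Both follow from the weighted AM–GM inequality. ∎

We have $J_k(H_k)=EB(H_k,E[H_k|X_{k-1}])$. Hence $J_k$ and $\mathcal C$ are nonnegative, convex and $q$-homogeneous. In particular, $\mathcal C^{1/q}$ is subadditive on nonnegative sequences, consistent or not.

### The upper bound

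**Lemma 9.** If $0\le Z\in L^q$, then $H_k=E[Z|X_{k-1},X_k]$ defines a consistent sequence with $\mathcal C(H)\le EZ^q$.

*Proof.* Consistency is clear. Let $Z_k=E[Z|\mathcal F_k]$. By the Markov property, the conditional expectation of $(Z_k,Z_{k-1})$ given $(X_{k-1},X_k)$ is $(H_k,E[Z|X_{k-1}])$. Jensen's inequality gives
$$
J_k(H_k)\le EB(Z_k,Z_{k-1})=EZ_k^q-EZ_{k-1}^q.
$$
Sum over $k$ and use $E[H_1|X_0]=Z_0$. ∎

Since $E[SZ]=\sum E[F_kH_k]$, duality gives $\|S^+\|_p,\|S^-\|_p\le N_p$. Therefore $\|S\|_p\le2^{1/p}N_p$.

### The lower bound

One can glue the $H_k$ into a Markov change of measure, but $\mathcal C(H)$ does not control the $L^q$ norm of the resulting density. We use a Bellman function instead, in the tradition of Burkholder's method. Its key property is the following curvature bound, whose constant does not depend on $p$.

**Lemma 10.** Let $R\in L^p$ be centered. Put $m(y)=E|y+R|^p/p$ and $G(z)=\sup_{y\in\mathbb R}(yz-m(y))$. Then
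$$
\Psi(z)=\frac5qz^q-G(z)
$$
is convex and nondecreasing on the half-line $z\ge E(4|R|)^{p-1}$.

*Proof.* Write $Y=y+R$. Then
$$
m'(y)=E\big[(Y^+)^{p-1}-(Y^-)^{p-1}\big],\qquad m''(y)=(p-1)E|Y|^{p-2}.
$$
The function $m'$ is an increasing bijection of $\mathbb R$, with inverse $G'$. Fix $z>E(4|R|)^{p-1}$ and let $y=G'(z)$.

If $y\le0$, then $z\le E|R|^{p-1}$, which is impossible. So $y>0$ and $Y^-\le|R|$. By Jensen's inequality,
$$
y^{p-1}\le E(Y^+)^{p-1}\le z+E|R|^{p-1}\le\tfrac54z.
$$
Hence $y\le\frac54z^{q-1}$, and $\Psi'(z)\ge0$.

On $\{|Y|>2y\}$ we have $|Y|\le2|R|$. Therefore
$$
z\le E|Y|^{p-1}\le2yE|Y|^{p-2}+E(2|R|)^{p-1}\le2yE|Y|^{p-2}+z/2 .
$$
It follows that $G''(z)=1/m''(y)\le4(q-1)y/z\le5(q-1)z^{q-2}$. Thus $\Psi''(z)\ge0$. ∎

By homogeneity it suffices to prove that $\sum E[F_kH_k]\le50$ whenever $\|S\|_p\le1/12$, $H$ is consistent and $\mathcal C(H)\le1$. Write $h_0=E[H_1|X_0]$, and $h_k=E[H_k|X_k]$ for $k\ge1$.

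**Step 1: reduction to a martingale.** Put $u_k=E[\sum_{j>k}F_j|X_k]$ and $D_k=F_k+u_k-u_{k-1}$. The $D_k$ are the differences of the martingale $E[S|\mathcal F_k]$, and $D_k$ is a function of $(X_{k-1},X_k)$. By consistency and $u_n=0$,
$$
\sum_kE[F_kH_k]=E[u_0h_0]+\sum_kE[D_kH_k]\le\tfrac1{12}+\sum_kE[D_kH_k].\tag{2}
$$
Let $R_k=\sum_{j>k}D_j=S-E[S|\mathcal F_k]$. Doob's inequality gives $\|\max_k|R_k|\|_p\le3\|S\|_p\le1/4$.

**Step 2: a correction of bounded cost.** We shall add a sequence $K$ to $H$ so that the sum lies in the range of Lemma 10. Set
$$
\xi_k=\big(4\max_{j\ge k}|R_j|\big)^{p-1},\qquad a_k=E[\xi_k|X_k],\qquad d_k=E[\xi_{k-1}-\xi_k|X_{k-1}].
$$
The $\xi_k$ decrease to $\xi_n=0$, and $\|\xi_0\|_q\le1$. Since $\xi_k$ depends only on $X_k,\dots,X_n$, we also have $a_k=E[\xi_k|\mathcal F_k]$. Consequently $d_k\ge0$ and $E[a_k|X_{k-1}]=a_{k-1}-d_k$.

Let $K_k=a_k+d_k$, so that $E[K_k|X_{k-1}]=a_{k-1}$. By the monotonicity in Lemma 8 and the convexity of $x^q$,
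$$
J_k(K_k)\le J_k(a_k)=Ea_k^q-E(a_{k-1}-d_k)^q\le Ea_k^q-Ea_{k-1}^q+qE[a_{k-1}^{q-1}d_k].
$$
Summing, and using $a_n=0$,
$$
\mathcal C(K)\le q\sum_kE\big[a_{k-1}^{q-1}(\xi_{k-1}-\xi_k)\big]\le qE\big[(\max_ka_k)^{q-1}\xi_0\big].
$$
Since $a_k\le E[\xi_0|\mathcal F_k]$, Doob's inequality in $L^q$ gives $\|\max_ka_k\|_q\le p$. Hölder's inequality now yields
$$
\mathcal C(K)\le q\,p^{1/(p-1)}\le4.\tag{3}
$$

**Step 3: dynamic programming.** Let $m_k(x,\cdot)$, $G_k(x,\cdot)$ and $\Psi_k(x,\cdot)$ be the functions of Lemma 10 for the law of $R_k$ given $X_k=x$. They satisfy
$$
-m_k(x,0)\le G_k(x,z)\le z^q/q\qquad(z\ge0).\tag{4}
$$
The right inequality holds because this conditional law is centered. In particular, all terms below are integrable.

Put $\tilde H_k=H_k+K_k$ and $z_k=h_k+a_k$. Then
$$
E[\tilde H_k|X_{k-1}]=z_{k-1},\qquad E[\tilde H_k|X_k]\ge z_k.
$$
Both $\tilde H_k$ and $z_k$ are at least $a_k\ge E[(4|R_k|)^{p-1}|X_k]$. Lemma 10 and conditional Jensen therefore give
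$$
E\Psi_k(X_k,\tilde H_k)\ge E\Psi_k(X_k,z_k).\tag{5}
$$

For each $y$, the Markov property and the definition of $G_k$ give
$$
m_{k-1}(X_{k-1},y)=E[m_k(X_k,y+D_k)|X_{k-1}]\ge yz_{k-1}+E[D_k\tilde H_k-G_k(X_k,\tilde H_k)|X_{k-1}].
$$
Rearrange, take the supremum over rational $y$, and integrate. Using (5) in the second line, we obtain
$$
\begin{aligned}
E[D_k\tilde H_k]&\le EG_k(X_k,\tilde H_k)-EG_{k-1}(X_{k-1},z_{k-1})\\
&\le\tfrac5qJ_k(\tilde H_k)+E\Psi_{k-1}(X_{k-1},z_{k-1})-E\Psi_k(X_k,z_k).
\end{aligned}
$$
The last two terms telescope, and $\Psi_n(x,z)=4z^q/q\ge0$. By (4),
$$
\sum_kE[D_k\tilde H_k]\le\tfrac5q\,\mathcal C(\tilde H)+\tfrac1pE|R_0|^p.
$$
Now $\mathcal C(\tilde H)\le2^{q-1}(\mathcal C(H)+\mathcal C(K))$ and $2^{q-1}\le q$. So (3) gives
$$
\sum_kE[D_k(H_k+K_k)]\le5\,\mathcal C(H)+21.\tag{6}
$$

**Step 4: removing the correction.** The sequence $K$ is unchanged when every $F_k$ changes sign. Applying (6) to $-S$ and $H=0$ gives $-\sum E[D_kK_k]\le21$. Hence $\sum E[D_kH_k]\le47$. Together with (2), this proves Theorem 1. ∎

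## 3. Stationary processes

### Proof of Theorem 2

*Upper bound.* Fix $m\le n$ and $Z\ge0$ with $\|Z\|_q\le1$. Regard the $H_k$ of Lemma 9 as functions of two states, and define $h_k(X_k)=E[Z|X_k]$. Put $H=\frac1n\sum_{k=1}^mH_k$. Then $E[ZS_m]=nE[FH]$ and $\mu(h^q)\le1$.

By convexity and Lemma 9, $nJ(H)\le1$. Also
$$
n^q\|\bar h-h\|_q^q=\|h_m-h_0\|_q^q\le2.
$$
Thus $\|S_m\|_p\le2^{1/p}4^{1/q}V_{n,p}\le4V_{n,p}$.

*Lower bound.* Let $H$ satisfy the constraint, and put $\rho=\bar h-h$. Then $n\|\rho\|_q\le1$. For $1\le j<n$ define a sequence $K^j$ by
$$
K_k^j=\begin{cases}E[\rho^-(X_j)|X_{k-1},X_k],&k\le j,\\ E[\rho^+(X_j)|X_{k-1},X_k],&k>j.\end{cases}
$$
For $k>j$, the variable $K_k^j$ depends only on $X_{k-1}$, so $J_k(K^j_k)=0$. Lemma 9 then gives $\mathcal C(K^j)\le\|\rho\|_q^q$.

The sequence $H'_k=H(X_{k-1},X_k)+\sum_jK_k^j$ is consistent, because
$$
E[H'_{k+1}-H'_k|X_k]=(h-\bar h+\rho^+-\rho^-)(X_k)=0.
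$$
By subadditivity, $\mathcal C(H')^{1/q}\le2$. Finally,
$$
\sum_kE[F(X_{k-1},X_k)H_k']=nE[FH]+\sum_jE\big[\rho^-(X_j)S_j+\rho^+(X_j)(S_n-S_j)\big].
$$
By Theorem 1, the left side is at most $1200\|S_n\|_p$ in absolute value. By Hölder's inequality, the last sum is at most $2\max_m\|S_m\|_p$ in absolute value. ∎

### Proof of Theorem 3

*Upper bound.* Fix $Z\ge0$ with $\|Z\|_q\le1$, and a lag $\delta>0$. Define functions $h_s$ and $H_s$ by
$$
h_s(X_s)=E[Z|X_s],\qquad H_s(X_s,X_{s+\delta})=E[Z|X_s,X_{s+\delta}].
$$
Let $h$ and $H$ be their averages over $s\in[0,t)$. These Bochner integrals exist because the integrands are bounded and weakly measurable in separable $L^q$ spaces. The function $h$ does not depend on $\delta$, and $E[ZA_tf]=\mu(fh)$.

Use the notation $J,\bar h$ for the pair $(X_0,X_\delta)$. Lemma 9, applied to the chain $(X_{r+k\delta})_k$, gives $\sum_{k\ge0}J(H_{r+k\delta})\le1$. Integrating over $r\in[0,\delta)$ and using convexity,
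$$
EB(H,h(X_0))=J(H)\le\delta/t.
$$
Moreover $h-\bar h\le\frac1t\int_{[0,\delta)}h_s\,ds$. By Hölder's inequality,
$$
EB(H,h(X_\delta))=J(H)+q\mu\big(h^{q-1}(h-\bar h)\big)\le3\delta/t.
$$
Put $g=h^{q/2}$. By (1),
$$
\tfrac12E(g(X_\delta)-g(X_0))^2\le E(H^{q/2}-g(X_0))^2+E(H^{q/2}-g(X_\delta))^2\le4(p-1)\delta/t.
$$
Since $\delta$ is arbitrary, $\mu(g^2)+\frac tp\mathcal E(g)\le5$. Duality gives $\|A_tf\|_p\le2^{1/p}5^{1/q}\,\mathcal W_{t,p}(f)\le5\,\mathcal W_{t,p}(f)$.

*Lower bound in discrete time.* Let $g$ satisfy the constraint, and put $h=g^{2/q}$. Generate a step by drawing $Y\sim\hat P(X_0,\cdot)$ and tossing a fair coin. Set $X_1=Y$ on heads and $X_1=X_0$ on tails. With $\Delta=(h(X_0)-h(Y))^+$, define
$$
\hat H=\begin{cases}h(X_0)-\Delta=\min\{h(X_0),h(Y)\}&\text{on heads},\\ h(X_0)+E[\Delta|X_0]&\text{on tails},\end{cases}
$$
and let $H=E[\hat H|X_0,X_1]$.

Then $E[H|X_0]=h(X_0)$. By reversibility, the law of $(X_0,X_1)$ weighted by $\hat H$ is symmetric. Hence $E[H|X_1]=h(X_1)$ as well.

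For $0\le b\le a$, concavity gives $a^{q/2-1}(a-b)\le\frac2q(a^{q/2}-b^{q/2})$. Note that $\hat H=0$ where $h(X_0)=0$. By Jensen's inequality and (1),
$$
J(H)\le(q-1)E[h(X_0)^{q-2}\Delta^2]\le\frac4pE\big[((g(X_0)-g(Y))^+)^2\big]=\frac8p\,\mathcal E(g).
$$
So the sequence $H(X_{k-1},X_k)$, $1\le k\le t$, is consistent and has cost at most 8. Theorem 1 with $F_k=f(X_{k-1})/t$ gives $|\mu(fh)|\le4800\|A_tf\|_p$.

*Lower bound in continuous time.* Let $\delta=t/n$. Let $T_k$ count the heads in the first $k$ tosses of an independent fair coin. The chain $Y_k=X_{2\delta T_k}$ is lazy and reversible, and its Dirichlet form is at most $\delta\mathcal E$. Hence
$$
\mathcal W_{t,p}(f)\le4800\,\Big\|\frac1n\sum_{k<n}f(Y_k)\Big\|_p.
$$
The function $\omega(r)=\|f(X_r)-f(X_0)\|_p$ is bounded and tends to zero with $r$. This follows from strong continuity for bounded $f$, and by approximation in general. For $k<n$ and $s\in[k\delta,(k+1)\delta]$,
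$$
E|2\delta T_k-s|\le\delta(\sqrt n+1)\to0.
$$
Thus $\|f(Y_k)-f(X_s)\|_p\to0$ uniformly in such $k$ and $s$. It follows that $\frac1n\sum_{k<n}f(Y_k)\to A_tf$ in $L^p$. ∎

## 4. Proofs of Corollaries 5 and 6

Let $g\ge0$ satisfy $\mu(g^2)\le1$ and $\mathcal E(g)\le p/t$. The map $x\mapsto(x\wedge4)^{2/q}$ is 8-Lipschitz on $[0,\infty)$, so
$$
|\mu(fg^{2/q})|\le8\|f\|_{-1}\sqrt{p/t}+\mu(|f|g^{2/q};\,g>4).\tag{7}
$$
By Theorem 3, it remains to bound the last term.

*Corollary 5.* On $\{g>4\}$ we have $g\le\frac43(g-\mu(g))$. Therefore
$$
\mu(g^2;\,g>4)\le2\operatorname{Var}_\mu g\le\frac{2p}{\lambda t}.
$$
Hölder's inequality in (7) gives the moment bound. The bound on $\|f\|_{-1}$ follows from Cauchy–Schwarz.

For the last claim, take a centered $\varphi$. Let $T=1/\lambda$, rounded up in discrete time, and put $v=\frac1T\int_{[0,T)}P_s\varphi\,ds$. Then $Lv=(P_T\varphi-\varphi)/T$, so the gap gives $\|v\|_2\le\|\varphi\|_2/2$. Hence
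$$
\tfrac12\|\varphi\|_2^2\le\langle\varphi,\varphi-v\rangle\le\mathcal E(\varphi)\,\frac1T\int_{[0,T)}s\,ds\le\frac{\mathcal E(\varphi)}{2\lambda}.\qquad∎
$$

*Corollary 6.* We use the standard decomposition into level sets. For $j\ge2$ put
$$
\varphi_j=(g-2^{j-1})^+\wedge2^{j-1},\qquad \pi_j=\mu(g>2^j),\qquad r_j=2j+\log_+(t/\tau).
$$
Since $\sum_j(\varphi_j(x)-\varphi_j(y))^2\le(g(x)-g(y))^2$, we have $\sum_j\mathcal E_0(\varphi_j)\le p/t$.

Also $\mu(\varphi_j>0)\le1/4$, so $\operatorname{Var}_\mu\varphi_j\ge\frac34\,4^{j-1}\pi_j$. The hypothesis gives
$$
4^j\pi_j\le C\tau r_j^\beta\mathcal E_0(\varphi_j)+C4^je^{-r_j}.
$$
By Hölder's inequality,
$$
\mu(|f|;\,g>2^j)\le r_j^\theta\pi_j^{1-1/r_j}\le e\,r_j^\theta(\pi_j+e^{-r_j}).
$$
The last term of (7) is therefore at most
$$
C\sum_{j\ge2}4^{-j/p}r_j^{\beta+\theta}\big(\tau\mathcal E_0(\varphi_j)+4^je^{-r_j}\big).
$$
To conclude, use $\sum_j4^je^{-r_j}\le C\tau/t$ and
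$$
\sup_j4^{-j/p}r_j^{\beta+\theta}\le C_{\beta,\theta}(p+\log_+(t/\tau))^{\beta+\theta}.\qquad∎
$$

## 5. Proof of Theorem 7

Write $r=|x|$ and $\ell=1-\kappa\in(0,2]$. Constants may depend on the diffusion and on $\eta$, and in (b) also on $f$. We use two known facts.

1. For small $\iota>0$, $\mu(e^{\iota r^\ell})<\infty$. For $\kappa\ge0$ this is [2, (2.2)]. For $\kappa<0$ it follows from the Lyapunov inequality $Le^{\iota r^\ell}\le-ce^{\iota r^\ell}$ outside a ball.
2. The equation $Lv=f$ has a solution $v\in\bigcap_{s>1}W^{2,s}_{\rm loc}$ with $|v|+|\nabla v|\le C(1+r)^N$ for some $N$, uniformly over the functions $f$ in the theorem. See [15] and [2, proof of Lemma 3.5]. The value of $N$ will not matter.

### Part (a)

We bound the occupation measure of a tilted process, as in Section 3. Here it is convenient to tilt by conditioning and to use entropy, as in Marton's transportation method.

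Increasing $\eta$ if necessary, assume $\eta+2\kappa\ge0$. This does not change $\gamma$. Let $A$ be an event with $P(A)\ge e^{-u}$, and put
$$
Q=P(\cdot|A),\qquad \nu(\varphi)=E_QA_t\varphi,\qquad \varepsilon=u/t.
$$
It suffices to prove
$$
|\nu(f)|\le C(\sqrt\varepsilon+u^\gamma/t),\tag{8}
$$
because we may then take for $A$ either tail event of $A_tf$.

We have $\nu\le e^u\mu$. Fact 1 and Hölder's inequality give $E_Q|X_s|^m\le C_mu^{m/\ell}$ for $m\ge0$.

For the test functions $\phi$ used below, the Itô–Krylov formula gives a square-integrable martingale
$$
M_t=\phi(X_t)-\phi(X_0)-\int_0^tL\phi(X_s)ds.
$$
For all real $\theta$, $E_Q\exp(\theta M_t-\theta^2\langle M\rangle_t/2)\le e^u$. Jensen's inequality and optimization in $\theta$ give $|E_QM_t|^2\le2uE_Q\langle M\rangle_t$. Thus
$$
|\nu(L\phi)|\le b_\phi+C\sqrt{\varepsilon\,\nu(|\nabla\phi|^2)},\qquad b_\phi=\frac1tE_Q\big[|\phi(X_0)|+|\phi(X_t)|\big].\tag{9}
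$$

**Radial test functions.** Fix $\iota$ small, and then $r_0\ge2$ large. Let $w(r)$ be a minimum of positive multiples of some of the functions $e^{\iota r^\ell}$, $r^{-2}$, $r^{-\kappa}$ and $r^{\eta+\kappa}$. Then $w'\le2\iota r^{-\kappa}w$ almost everywhere on $[r_0-1,\infty)$. Suppose that on this half-line
$$
w\le\alpha e^{\iota r^\ell},\qquad w\le\Lambda r^{-\kappa}.
$$
Let $\chi$ be a smooth cutoff rising from 0 to 1 on $[r_0-1,r_0]$, and put $\phi(x)=\int_0^{|x|}\chi w$. For $r>r_0$ the drift condition gives
$$
L\phi\le wr^{-\kappa}(-\mathfrak r+C\iota+Cr^{\kappa-1})\le-\tfrac{\mathfrak r}2wr^{-\kappa}.
$$
For $r\le r_0$ we have $L\phi\le C\alpha$.

The quantity $I=\nu(wr^{-\kappa};\,r>r_0)$ is finite, and $\nu(|\nabla\phi|^2)\le\Lambda(I+C\alpha)$. Inserting these bounds in (9) and absorbing $I$ gives
$$
\nu(wr^{-\kappa};\,r>r_0)\le C(\alpha+\varepsilon\Lambda+b_\phi).\tag{10}
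$$

**The inner region.** First let $\varepsilon$ be so small that the solution $R$ of $R^2e^{\iota R^\ell}=1/\varepsilon$ is at least $2r_0$. Apply (10) with
$$
w=\min\{e^{\iota r^\ell},\,\varepsilon^{-1}r^{-2}\}.
$$
Here $\alpha=1$, $\Lambda=1/\varepsilon$ and $b_\phi\le2/(t\varepsilon)\le2$. We get $\nu(r^{-\kappa}e^{\iota r^\ell};\,r_0<r\le R)\le C$. Since $(3/4)^\ell>1/2$, for every $m\ge0$,
$$
\nu\big((1+r)^m;\,r\le R\big)\le C_m,\qquad \nu\big(r^m;\,\tfrac34R\le r\le R\big)\le C_m\sqrt\varepsilon.\tag{11}
$$

Take a smooth cutoff $\zeta$ equal to 1 for $r\le\frac34R$ and 0 for $r\ge R$, with derivatives bounded uniformly in $R$. The function $L(\zeta v)-f1_{\{r\le R\}}$ is supported on the shell in (11) and is polynomially bounded there. Applying (9) to $\zeta v$ and using (11),
$$
|\nu(f;\,r\le R)|\le CR^N/t+C\sqrt\varepsilon\le C\sqrt\varepsilon.\tag{12}
$$
The last step uses $1/t\le\varepsilon$ and $R^N\sqrt\varepsilon\le C$.

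The remaining values of $\varepsilon$ are bounded below. For these, set $R=r_0$. The bound $|\nu(f;\,r\le R)|\le C\sqrt\varepsilon$ is then trivial.

**The outer region.** Define $\rho$ by $\rho^\ell=\frac2\iota(u+\log_+(1/\varepsilon))$. Then
$$
\nu(r^\eta;\,r>\rho)\le e^{u-\iota\rho^\ell/2}\mu(r^\eta e^{\iota r^\ell/2})\le C\sqrt\varepsilon.\tag{13}
$$
Choose $C_1$, independent of $\varepsilon$, such that $C_1\sqrt\varepsilon\,e^{\iota r^\ell}\ge r^{\eta+\kappa}$ for $r\ge R$. Apply (10) with
$$
w=\min\{C_1\sqrt\varepsilon\,e^{\iota r^\ell},\ r^{\eta+\kappa},\ \Lambda r^{-\kappa}\},\qquad \Lambda=\rho^{\eta+2\kappa}=\rho^{\ell(\gamma-1)}.
$$
Then $wr^{-\kappa}=r^\eta$ for $R<r\le\rho$. Since $\phi\le Cr^{\ell\gamma}$, we have $b_\phi\le Cu^\gamma/t$. Also $\varepsilon\Lambda\le C(u^\gamma/t+\sqrt\varepsilon)$. Hence
$$
\nu(r^\eta;\,R<r\le\rho)\le C(\sqrt\varepsilon+u^\gamma/t).
$$
Together with (12) and (13), this proves (8). ∎

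### Part (b)

The upper bound follows by integrating the tail in (a), and from $\|A_tf\|_p\le\|f\|_p\le Cp^{\eta/\ell}$.

For the lower bound, the process is reversible with $\mu\propto e^{-U}$ and $\mathcal E(g)=\mu(|\nabla g|^2)$. We insert two test functions in Theorem 3.

First let $R=R_0p^{1/\ell}$, where $R_0\ge1$ is such that $f\ge cr^\eta$ for $r\ge R_0$. Fix a nonzero smooth $\psi$ supported in $\{1\le r\le2\}$, with $0\le\psi\le1$. Put
$$
g=R^{-d/2}\psi(x/R)e^{U/2}.
$$
Then $\mu(g^2)$ is a positive constant, $\mathcal E(g)\le CR^{-2\kappa}$, and $g^{2/p}\le C$. Consequently $\mu(fg^{2-2/p})\ge cR^\eta$. After normalizing $g$,
$$
t\,\mathcal W_{t,p}(f)\ge\frac{ctR^\eta}{1+tR^{-2\kappa}/p}\ge c\min\{tp^{\eta/\ell},\,p^\gamma\}.
$$
If $t\le p$ this suffices, because then $\sqrt{tp}\le p^\gamma$.

If $t>p$, fix $\varphi\in C_c^\infty$ with $|\varphi|\le1/2$ and $\mu(f\varphi)\ne0$. The function $g=(1+\sqrt{p/t}\,\varphi)^{q/2}$ satisfies $\mu(g^2)+\frac tp\mathcal E(g)\le C$. It gives $t\,\mathcal W_{t,p}(f)\ge c\sqrt{tp}$. Combining the two bounds proves (b). ∎

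## References

1. R. Adamczak, W. Bednorz, *Exponential concentration inequalities for additive functionals of Markov chains*, arXiv:1201.3569.
2. C. Aeckerle-Willems, C. Strauch, L. Trottner, *Concentration analysis of multivariate elliptic diffusion processes*, arXiv:2206.03329 (June 2022 version).
3. M. Bazhba, J. Blanchet, R. Laeven, B. Zwart, *Large deviations asymptotics for unbounded additive functionals of diffusion processes*, arXiv:2202.10799.
4. P. Cattiaux, A. Guillin, *Deviation bounds for additive functionals of Markov processes*, ESAIM Probab. Stat. 12 (2008).
5. D. Chafaï, *Entropies, convexity, and functional inequalities*, J. Math. Kyoto Univ. 44 (2004).
6. M. Donsker, S. R. S. Varadhan, *Asymptotic evaluation of certain Markov process expectations for large time, I*, Comm. Pure Appl. Math. 28 (1975).
7. A. Durmus, E. Moulines, A. Naumov, S. Samsonov, M. Sheshukova, *Rosenthal-type inequalities for linear statistics of Markov chains*, arXiv:2303.05838.
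8. F. Gao, A. Guillin, L. Wu, *Bernstein type's concentration inequalities for symmetric Markov processes*, arXiv:1002.2163.
9. D. Huang, X. Li, *Bernstein-type inequalities for Markov chains and Markov processes: a simple and robust proof*, arXiv:2408.04930.
10. C. Kipnis, S. R. S. Varadhan, *Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions*, Comm. Math. Phys. 104 (1986).
11. R. Latała, *Estimation of moments of sums of independent real random variables*, Ann. Probab. 25 (1997).
12. R. Latała, K. Oleszkiewicz, *Between Sobolev and Poincaré*, Lecture Notes in Math. 1745 (2000).
13. P. Lezaud, *Chernoff and Berry–Esséen inequalities for Markov processes*, ESAIM Probab. Stat. 5 (2001).
14. A. Naor, S. Rao, O. Regev, *Concentration of Markov chains with bounded moments*, Ann. Inst. H. Poincaré Probab. Stat. 56 (2020).
15. É. Pardoux, A. Veretennikov, *On the Poisson equation and diffusion approximation I*, Ann. Probab. 29 (2001).
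16. P. Peskun, *Optimum Monte-Carlo sampling using Markov chains*, Biometrika 60 (1973).
17. L. Rey-Bellet, K. Spiliopoulos, *Irreversible Langevin samplers and variance reduction: a large deviations approach*, Nonlinearity 28 (2015).
18. L. Wu, *A deviation inequality for non-reversible Markov processes*, Ann. Inst. H. Poincaré Probab. Stat. 36 (2000).
19. J.-X. Zhu, *Bernstein-type inequalities for Markov processes via resolvent estimates*, arXiv:2611.21444.
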